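\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lec}{\lesssim}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Adkins--Nappi wave maps without symmetry]{Conditional soliton resolution for Adkins--Nappi wave maps without symmetry}
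\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Adkins--Nappi system is a semi-linear relative of the Skyrme model in which a map from $\R^{1+3}$ to the $3$-sphere is coupled to a Maxwell field. We consider it with no symmetry assumption and no restriction on the degree or the energy. We prove that a solution which stays bounded in $H^{10}$ resolves in the energy norm into finitely many solitons and a free wave, along times that can be chosen in any sequence of long intervals. If there is not enough energy for two solitons, the resolution holds for all large times. For wave maps from $\R^{1+3}$ into a compact manifold the same hypothesis implies scattering, so a homotopically nontrivial wave map cannot stay bounded.
\end{abstract}

\maketitle

\section{Introduction}

Wave maps $U:\R^{1+3}\to\Sp^3$, the nonlinear $\sigma$-model of particle physics, are energy supercritical. They can form singularities \cite{Sh}, and they have no nonconstant static solution of finite energy. Skyrme, and later Adkins and Nappi \cite{AN}, added terms to the Lagrangian in order to produce topological solitons. The basic dynamical question about such a model is whether a large solution settles down to solitons and radiation.

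The available answers concern equivariant solutions. Small data scatter by \cite{GNR}. Lawrie \cite{L} proved that an equivariant Adkins--Nappi map of degree zero scatters if its critical norm stays bounded. Lawrie and Rodriguez \cite{LR} showed that in every degree such a map relaxes to the equivariant soliton. Related results are \cite{KLS} for exterior wave maps, \cite{DL} for the $\sigma$-model, and the recent work of Jeong \cite{J} on the corotational Skyrme model. The rigidity arguments in \cite{L,LR} use the channels of energy method of Duyckaerts, Kenig and Merle, see \cite{DKM}. They depend on the fact that only finitely many independent radial waves fail to radiate, and on the analysis of an ordinary differential equation.

Without symmetry, resolution along a sequence of times is known for energy critical problems \cite{DJKM,G}, and conditional scattering is known for defocusing power nonlinearities \cite{KV,DLMM}. Both rest on monotonicity formulas which have no known counterpart here. In this paper we remove the symmetry assumption for the Adkins--Nappi system by a different argument.

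\subsection{Adkins--Nappi wave maps}
Let $N$ be a closed manifold, isometrically embedded in a Euclidean space, with second fundamental form $\mathrm{II}$. Let $\Omega$ be a closed $3$-form on $N$. The unknown is $u=(U,E,B)$, where $U$ takes values in $N$ and $E,B$ in $\R^3$. Write $U_i=\p_iU$ and $\Box=\p_t^2-\Delta$, and sum over repeated indices. The system is
\begin{equation}\label{an}
\begin{aligned}
&\Box U=\mathrm{II}_U(U_t,U_t)-\mathrm{II}_U(U_i,U_i)+\mathcal F,\\
&E_t=\curl B-\mathbf j,\quad B_t=-\curl E,\quad \dv E=\varrho,\quad \dv B=0,
\end{aligned}
\end{equation}
where $\varrho=\Omega(U_1,U_2,U_3)$, $\mathbf j_i=-\frac12\epsilon_{ijk}\Omega(U_t,U_j,U_k)$, and $\mathcal F\in T_UN$ is defined by
\[
\ang{\mathcal F,Z}=B_i\,\Omega(Z,U_t,U_i)-\tfrac12\epsilon_{ijk}E_i\,\Omega(Z,U_j,U_k).
\]
When $N=\Sp^3$ and $\Omega$ is twice the volume form, this is the Adkins--Nappi system, and its equivariant reduction is the equation of \cite{L,LR}. When $\Omega=0$ and $E=B=0$ it is the wave map equation.

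Put $v=(U_t,\nabla U,E,B)$. The energy and momentum densities are
\[
e=\tfrac12|v|^2,\qquad p=-\ang{U_t,\nabla U}+E\times B .
\]
They satisfy $e_t+\dv p=0$, and $\E=\int e$ and $\mathcal P=\int p$ are conserved. A solution with $v\in L^\infty_tL^2_x$ has a constant value $U_\infty$ at infinity, with $U-U_\infty\in L^6$. A \emph{free wave} is a finite energy vector $v_L=(\p_t\varphi,\nabla\varphi,E,B)$, where $\varphi$ takes values in $T_{U_\infty}N$, $\Box\varphi=0$, and $(E,B)$ solves the vacuum Maxwell equations. A \emph{soliton} is a solution of finite, nonzero energy of the form $Q(t,x)=Q(0,x-\ell t)$ with $|\ell|<1$, that is, a Lorentz transform of a static solution. We write $v_Q$ for its vector $v$.

\begin{thm}\label{main}
Let $u$ solve \eqref{an} on its maximal interval $[0,T_+)$, and assume that
\begin{equation}\label{bound}
M:=\sup_{0\le t<T_+}\|v(t)\|_{H^{10}(\R^3)}<\infty .
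\end{equation}
Then $T_+=\infty$, and there is a free wave $v_L$ with the following property. Let $I_n$ be intervals with $\inf I_n\to\infty$ and $|I_n|\to\infty$. After passing to a subsequence, there are times $t_n\in I_n$, an integer $J\ge0$, solitons $Q^1,\dots,Q^J$, and points $x_n^j$ with $|x_n^i-x_n^j|\to\infty$ for $i\ne j$, such that
\begin{equation}\label{res}
\Big\|v(t_n)-v_L(t_n)-\sum_{j=1}^Jv_{Q^j}(0,\cdot-x_n^j)\Big\|_{H^s}\to0\qquad(0\le s<10).
\end{equation}
Moreover $\E(u)=\E(v_L)+\sum_j\E(Q^j)$.
\end{thm}

Let $\mathfrak m\in(0,\infty]$ be the infimum of the energies of the solitons with $\|v_Q\|_{H^{10}}\le M$. Its positivity follows from Lemma \ref{chain}.

\begin{thm}\label{one}
In Theorem \ref{main}, suppose that $J\ge2$ never occurs. This is the case if $\E(u)-\E(v_L)<2\mathfrak m$. Then either $\|v(t)-v_L(t)\|_{H^s}\to0$, or there are a function $x(t)$ and a family $\mathcal K$ of solitons, compact in the energy norm, such that
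\[
\inf_{Q\in\mathcal K}\|v(t)-v_L(t)-v_Q(0,\cdot-x(t))\|_{H^s}\to0\quad\text{as }t\to\infty\qquad(0\le s<10).
\]
\end{thm}

\begin{cor}\label{wm}
A wave map $U:[0,T_+)\times\R^3\to N$ satisfying \eqref{bound} is global and scatters to a free wave, and $U(t)\to U_\infty$ uniformly. In particular, if $U(0)$ represents a nonzero element of $\pi_3(N)$, then $\|\p U(t)\|_{H^{10}}$ is unbounded on $[0,T_+)$.
\end{cor}

\begin{rem}
Some hypothesis like \eqref{bound} is necessary. A wave map into an equator $\Sp^2\subset\Sp^3$ solves the Adkins--Nappi system with $E=B=0$. The singular maps $\R^{1+2}\to\Sp^2$ of \cite{RR}, extended in a third variable and truncated, therefore give finite time blow-up.
\end{rem}

\begin{rem}
The hypothesis \eqref{bound} is subcritical. It is stronger than the critical bound used in \cite{L,LR}, so those theorems are not contained in ours. When several solitons are present we do not prove \eqref{res} along every sequence. Proposition \ref{prof} gives such a decomposition along a subsequence of every sequence, but its profiles are only known to be non-radiating, and we do not exclude elastic encounters of solitons.
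\end{rem}

The proof has two halves. In Sections \ref{small} and \ref{cc} we combine the energy flux through light cones with the null structure of \eqref{an}, in the spirit of Eardley and Moncrief \cite{EM}. This shows that limits of the solution at late times do not radiate, and that they carry all the energy not contained in $v_L$. The second statement uses the double Duhamel pairing of \cite{CKSTT,T}. Its use along subluminal trajectories, and the derivation of subluminality from the flux, go back to Killip and Visan \cite{KV}.

In Section \ref{rig} we show that a non-radiating solution confined near a single curve is a soliton. The key point is Lemma \ref{div}: the absence of radiation forces the curve to be essentially straight and the time dependent multipole moments to vanish to all orders. A Carleman estimate with polynomial weights, a classical tool for the Helmholtz equation, finishes the argument. The strategy of proving stationarity by infinite order vanishing and unique continuation from infinity appears in the work of Alexakis and Schlue \cite{AS} on time-periodic spacetimes, which builds on \cite{ASS}.

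\section{Preliminaries}

The local theory in $H^{10}$ is classical, and it gives $T_+=\infty$ under \eqref{bound}. From now on every solution satisfies $\|v(t)\|_{H^{10}}\le M$, and implicit constants may depend on $M$, $N$ and $\Omega$. We write $X=(t,x)$ and measure space-time distances in the Euclidean metric. The derivatives of $v$ of order at most $8$ are bounded. Hence translates of solutions, defined on intervals exhausting $\R$, have subsequences converging in $C^7_{\rm loc}$ to solutions on $\R^{1+3}$. \emph{Limits} of solutions are taken in this sense. Put
\[
\phi=U-U_\infty,\qquad a=|\phi|+|v| .
\]
The amplitude $a$ is bounded and Lipschitz. It tends to $0$ as $|x|\to\infty$, locally uniformly in $t$.

\subsection{First order form}
Let $\phi^\top$ be the orthogonal projection of $\phi$ onto $T_{U_\infty}N$. On functions with values in $\R\times\R^3\times\R^3\times\R$ define
\[
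\D(f,\mathbf e,\mathbf b,g)=(-\dv\mathbf e,\ \curl\mathbf b-\nabla f,\ -\curl\mathbf e-\nabla g,\ -\dv\mathbf b).
\]
Let $q$ consist of the block $(0,E,B,0)$ and of one block $(-\varphi_t,\nabla\varphi,0,0)$ for each component $\varphi$ of $\phi^\top$. With $\D=A_i\p_i$ acting on each block,
\begin{equation}\label{first}
(\p_t-\D)q=\NN,
\end{equation}
where $\NN$ has the blocks $(\varrho,-\mathbf j,0,0)$ and $(-\Box\varphi,0,0,0)$. We write $\NN_0=\Box\phi^\top$. The operator $\D$ is skew-adjoint and $\D^2=\Delta$. Set
\[
S(t)=e^{t\D},\qquad L=\p_t+\D,\qquad A(\om)=\om_iA_i .
\]
Where $\phi$ is small, $(\phi,v)$ is a smooth function of $(\phi^\top,q)$, and
\begin{equation}\label{tan}
a\lec|\phi^\top|+|q|,\qquad |v|\lec|q|,\qquad |\p\phi-\p\phi^\top|\lec|\phi||v| .
\end{equation}
There $\NN$ is the sum of a cubic form in $q$ and a quadratic form in $q$. The coefficients are smooth in $\phi^\top$, and those of the quadratic form vanish at $\phi^\top=0$.

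\subsection{Energy flux}
For $\om\in\Sp^2$ let $e_\om=e-\om\cdot p$. Then
\[
2e_\om=|U_t+\p_\om U|^2+|\nabla_{\om^\perp}U|^2+(\om\cdot E)^2+(\om\cdot B)^2+|E_{\om^\perp}+\om\times B|^2 .
\]
The expressions $\mathrm{II}(U_t,U_t)-\mathrm{II}(U_i,U_i)$ and $\Omega(\cdot,U_\alpha,U_\beta)$ vanish when the first two terms above vanish. Also, the projection of $\mathrm{II}_U$ onto $T_{U_\infty}N$ is $O(|\phi|)$. Therefore
\begin{equation}\label{null}
|\NN|\lec a\,|v|\,e_\om^{1/2}\quad\text{for every }\om\in\Sp^2 .
\end{equation}
In particular $\|\NN(t)\|_{L^1}\lec1$.

On any graph $t=h(x)$ with $|\nabla h|\le1$, energy conservation gives $\int(e-\nabla h\cdot p)\,dx\le\E$. If $\nabla h=z\om$ with $0\le z\le1$, the integrand is at least $e_\om/2$. By the trace inequality, the integral of $|v(t)|^2$ over any sphere or plane is $O(1)$. So if $\Sigma$ is a light cone or a null hyperplane and $\mathbb B$ is a ball of radius $\rho\ge1$, then for every set $D\subset\Sigma\cap\mathbb B$
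\begin{equation}\label{ball}
\int_D|\NN|\,dx\lec\rho^{1/2}\sup_Da .
\end{equation}

\begin{lem}\label{cone}
Let $D$ be a measurable subset of the domain of a solution, let $|z|\le1$, and put $b(r)=\sup_{|y|=r}(a1_D)(t+zr,x+y)$. Then
\[
\Big(\int_{\R^3}\frac{(|\NN|1_D)(t+z|y|,x+y)}{|y|}\,dy\Big)^2\lec\int_0^\infty\ang r^{-11/10}\,b(r)^{14/5}\,dr .
\]
In particular the integral on the left is $O(\sup_Da^{7/5})$, and its part over $|y|\ge T$ is $O(T^{-1/20})$.
\end{lem}

\begin{proof}
The region $|y|\le1$ contributes $O(\int_0^1b^3)$. On the sphere $|y|=r$ the integral of $|v|^21_D$ is $\lec\min(1,r^2b^2)\le(rb)^{4/5}$. By \eqref{null}, the flux bound and Cauchy--Schwarz, the region $T\le|y|\le2T$ contributes $\lec T^{-3/5}(\int_T^{2T}b^{14/5})^{1/2}$. Sum over dyadic $T\ge1$ by Cauchy--Schwarz.
\end{proof}

\subsection{Fundamental solutions}
Let $G_\pm=\delta(t\mp|x|)/4\pi|x|$, so that $S(t)$ has kernel $L(G_+-G_-)$. For $\beta\in C^\infty(\Sp^2)$ set
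\[
G_\beta=-\frac1{8\pi^2}\int_{\Sp^2}\beta(\om)\,\delta'(t-\om\cdot x)\,d\om,\qquad K_\beta=G_+-G_\beta .
\]
Then $\Box K_\beta=\delta$. Write $x=r\nu$, and let $\bar\beta(z,\nu)$ be the mean of $\beta$ on the circle $\om\cdot\nu=z$, which is smooth on $[-1,1]\times\Sp^2$. Since $\int\beta(\om)\delta(t-\om\cdot x)d\om=2\pi r^{-1}\bar\beta(t/r,\nu)1_{|t|<r}$, we have
\begin{equation}\label{K}
K_\beta=(1-\beta(\nu))G_++\beta(-\nu)G_-+\frac{\p_z\bar\beta(t/r,\nu)}{4\pi r^2}\,1_{|t|<r}.
\end{equation}
Thus $K_0=G_+$, $K_1=G_-$, and $K_\beta$ is a measure supported in $|t|\le|x|$. Because $r^{-2}1_{|t|<r}=\int_{-1}^1r^{-1}\delta(t-zr)dz$, Lemma \ref{cone} gives
\begin{equation}\label{Kest}
|K_\beta|*(|\NN|1_D)\lec_\beta\sup_Da^{7/5}.
\end{equation}
The spatial Fourier transform of $G_\beta$ is $[\beta(-\hat k)e^{it|k|}-\beta(\hat k)e^{-it|k|}]/2i|k|$, where $\hat k=k/|k|$. It follows that
\begin{equation}\label{KL2}
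LG_\beta(t)=S(t)\Pi_\beta,\qquad \|LK_\beta*h\|_{L^\infty L^2}\lec_\beta\|h\|_{L^1L^2},
\end{equation}
where $\Pi_\beta$ is a bounded Fourier multiplier commuting with $S(t)$.

Let $\mathcal C=\{|x|<t<1\}$. Fix $\eta\in C_c^\infty(\mathcal C)$ with integral one and with vanishing moments of orders $1,\dots,7$, and put $\eta_s=s^{-4}\eta(\cdot/s)$. Suppose that on $X-\mathcal C$ we have $|\Psi|\le\delta$ and $\|L\Psi\|_{C^8}\lec1$. Comparing $L\Psi$ with $\eta_s*L\Psi$ gives $|L\Psi(X)|\lec s^8+\delta/s$ for $s\le1$, and hence
\begin{equation}\label{interp}
|L\Psi(X)|\lec\delta^{8/9}.
\end{equation}

\section{Small amplitude theory}\label{small}

\subsection{Radiation}
A solution on $\R^{1+3}$ is \emph{non-radiating} if $S(-t)q(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. Solitons are non-radiating, since solutions of $\p_t\zeta=\D\zeta$ with data in $C_c^\infty$ tend to zero uniformly.

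\begin{lem}\label{rad}
Let $u$ be a solution on $[0,\infty)$. Then $S(-t)q(t)$ has a weak limit $q_+$, and $q_L(t)=S(t)q_+$ is the vector associated with a free wave $v_L$. Every limit of translates $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$ is non-radiating. So is every limit of translates of a non-radiating solution.
\end{lem}

\begin{proof}
Let $\zeta(t)=S(t)\zeta_0$ with $\zeta_0\in C_c^\infty$. It is $O(|t|^{-1})$ and is supported at bounded distance from the cone $|x|=|t|$. By \eqref{first} and Lemma \ref{cone}, any solution satisfies
\begin{equation}\label{tail}
|\ang{q(t),\zeta(t)}-\ang{q(t'),\zeta(t')}|\lec_\zeta T^{-1/20}\quad\text{if }t,t'\ge T\text{ or }t,t'\le-T .
\end{equation}
So $q_+$ exists. The vectors associated with free waves form a closed subspace, invariant under $S(t)$. The part of $q(t)$ orthogonal to it is the Coulomb field $\nabla\Delta^{-1}\varrho(t)$, and $\varrho$ is bounded in $L^1$. The pairing of this field with $S(t)\zeta_0$ tends to zero when $\hat\zeta_0\in C_c^\infty(\R^3\setminus0)$. Hence $q_+$ lies in the subspace.

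Apply \eqref{tail} to the translates $q_n$. Up to $O(T^{-1/20})$, the pairings $\ang{q_n(T),\zeta(T)}$ and $\ang{q_n(-T),\zeta(-T)}$ equal the pairings of $q_+$ and of $q(0)$ with $\zeta(-t_n,\cdot-x_n)$. These tend to zero, so the limit satisfies $|\ang{q(\pm T),\zeta(\pm T)}|\lec_\zeta T^{-1/20}$. By \eqref{tail}, the same inequality holds for all translates of a non-radiating solution, and it passes to limits.
\end{proof}

\begin{lem}\label{rep}
For a non-radiating solution and every $\beta$,
\[
LG_\beta*\NN=0,\qquad q=L(K_\beta*\NN),\qquad \phi^\top=K_\beta*\NN_0 .
\]
\end{lem}

\begin{proof}
Use the source $\NN1_{|t|<T}$ in Duhamel's formula and in the first identity of \eqref{KL2}. As $T\to\infty$ the boundary terms tend weakly to zero, and the convolutions converge by \eqref{Kest}. This gives the first two identities. By the second, $\phi^\top-K_\beta*\NN_0$ is constant. Both terms tend to zero as $|x|\to\infty$, by Lemma \ref{cone}.
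\end{proof}

\subsection{The set of large amplitude}
Given $T_*>1$, say that $Y$ \emph{precedes} $X$, and that $X$ \emph{follows} $Y$, if $X-Y=(t,x)$ with $|x|\le t$ and $1\le t\le T_*$.

\begin{lem}\label{chain}
There are $\e_0,T_*>0$ such that every nontrivial non-radiating solution has a point with $a\ge\e_0$. Each such point is preceded and followed by points with $a>2\e_0$.
\end{lem}

\begin{proof}
Let $\e$ be small, and suppose that $a\le\e$ on the solid backward cone from $Y$ down to a depth $T\ge2$. Lemmas \ref{cone} and \ref{rep} with $\beta=0$, together with \eqref{interp} and \eqref{tan}, give
\begin{equation}\label{key}
a(Y)\le C(\e^{7/5}+T^{-1/20})^{8/9}.
\end{equation}
Since $\frac75\cdot\frac89>1$, we may fix $\e_0$ and $T_*$ so that the right side is less than $\e_0$ for $\e=3\e_0$ and $T=T_*-1$. If $\sup a\le\e_0$, then \eqref{key} with $T=\infty$ gives $a=0$.

Suppose that $a\le2\e_0$ at all points preceding $X$. By \eqref{key} there is no first time at which $a$ reaches $3\e_0$ in the remaining tip of the cone. Then \eqref{key} gives $a(X)<\e_0$. The forward statement follows by using $\beta=1$ and reversing time.
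\end{proof}

In particular a nontrivial non-radiating solution has energy $\gtrsim1$. For such a solution put $\ZZ=\{a\ge\e_0\}$.

Now let $u$ be a solution on $[0,\infty)$. By Lemmas \ref{rad} and \ref{chain} and compactness, if $T_0$ is large then each point with $a\ge\e_0$ and $t\ge T_0$ is preceded and followed by points with $a\ge\e_0$. In this case put $\ZZ=\{a\ge\e_0,\ t\ge T_0\}$.

In both cases $d$ denotes the distance to $\ZZ$. The same compactness argument shows that $a\to0$ as $d\to\infty$, provided in the second case that also $t\to\infty$. A \emph{chain} is a sequence in $\ZZ$ each of whose points precedes the next. Each point of $\ZZ$ lies on a chain which continues forever forward. It continues backward forever in the first case, and to a time less than $T_0+T_*$ in the second.

\begin{lem}\label{geom}
There is $\theta<1$ such that the following hold.

\textup{(a)} Two points of a chain satisfy $|x-x'|\le\theta|t-t'|+C$. For each $t_0$, with $t_0\ge T_0+T_*$ in the second case, $\ZZ$ lies in $O(1)$ sets of the form $\{|x-x_j|\le\theta|t-t_0|+C\}$.

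\textup{(b)} If $\Sigma$ is a light cone and $\rho\ge1$, then $\Sigma\cap\{d\le\rho\}$ is covered by $O(1)$ balls of radius $O(\rho)$.
\end{lem}

\begin{proof}
There are $R_*,c_*>0$ such that, after increasing $T_0$,
\begin{equation}\label{lower}
\int_{|Y-X|\le R_*}e_\om\,dY\ge c_*\qquad(X\in\ZZ,\ \om\in\Sp^2).
\end{equation}
Otherwise some nontrivial limit has $e_\om\equiv0$. Then $U$ is constant on the planes orthogonal to $\om$, so $U=U_\infty$ and $\varrho=0$. The field $B$ is tangent to these planes, and $\dv B=\dv E=0$ say that it is divergence and curl free on them. Being square integrable, it vanishes, and so does $E$. This is a contradiction.

Along a chain, $\sigma=t-\om\cdot x$ is nondecreasing. The balls in \eqref{lower} centered at its points have bounded overlap. The integral of $e_\om$ over a slab $\sigma_1<t-\om\cdot x<\sigma_2$ is at most $\E(\sigma_2-\sigma_1)$. Hence $t'-t\lec\sigma'-\sigma+1$ for $t'>t$, uniformly in $\om$, which is the first claim in (a). By \eqref{lower}, $\ZZ\cap\{|t-t_0|\le T_*\}$ is covered by $O(1)$ unit balls. The second claim follows by moving along chains.

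For (b), let $Y_1,\dots,Y_n\in\ZZ$ lie within $\rho$ of $\Sigma$, and at distance at least $C\rho$ from each other and from the vertex, with $C$ large. Consider the next $\lceil\rho\rceil$ points of a chain from each $Y_i$. The balls \eqref{lower} around all these points have bounded overlap, and the direction $\om$ of the generators of $\Sigma$ is nearly constant on each ball. The balls are swept out by time translates of $\Sigma$ through distances $O(\rho)$. The flux bound gives $n\rho\lec\rho$.
\end{proof}

\begin{lem}\label{plane}
If a non-radiating solution satisfies $a\lec\ang d^{-3/4}$, then
\[
(1-A(\om))\int\NN\,\psi'(t-\om\cdot x)\,dX=0\qquad(\om\in\Sp^2,\ \psi\in C_c^\infty(\R)),
\]
and the integral converges absolutely. That is, $L\NN$ annihilates these plane waves.
\end{lem}

\begin{proof}
By Lemma \ref{geom}(a), $\ZZ\subset\{|x|\le\theta|t|+C\}$ for a constant $C$ depending on the solution. So on the hyperplane $t-\om\cdot x=\sigma$ we have $d\gtrsim|X|$ when $|X|\gg\ang\sigma$. By \eqref{ball},
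\[
m(\sigma,\om)=(1-A(\om))\int\NN(\sigma+\om\cdot x,x)\,dx
\]
converges absolutely and locally uniformly, is continuous, and is $O(\ang\sigma^{1/2})$. The identity $LG_\beta*\NN=0$ says that $\int\be(\om)m(t-\om\cdot x,\om)d\om$ is affine in $t$. Take $x=0$. By the growth bound, $\int\beta(\om)m(t,\om)d\om$ is constant in $t$ for every $\beta$. So $m$ does not depend on $\sigma$.
\end{proof}

\section{Concentration compactness}\label{cc}

In this section $u$ is a solution on $[0,\infty)$.

\subsection{Profile decomposition}
Given $t_n\to\infty$, consider families of sequences $x_n^1,\dots,x_n^J$, defined along a subsequence, such that $|x_n^i-x_n^j|\to\infty$ for $i\neq j$ and $u(t_n+\cdot,x_n^j+\cdot)$ has a nontrivial limit $w^j$. The $w^j$ are non-radiating and have energy $\gtrsim1$, so $J\lec1$. Choose a family with $J$ maximal. We call the $w^j$ the \emph{profiles}, and write $v^j,q^j,\NN^j$ for the associated quantities.

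\begin{prop}\label{prof}
We have $\|v(t_n)-v_L(t_n)-\sum_jv^j(0,\cdot-x_n^j)\|_{L^2}\to0$, and $\E(u)=\E(v_L)+\sum_j\E(w^j)$.
\end{prop}

We first split the source into a dispersed part and a part which is integrable on light cones. Let $\e>0$ be small. Choose $T_1\ge T_0+T_*$ and $R_1$ large, so that $a\le\e$ when $t\ge T_1$ and $d\ge R_1$. Define
\[
\mu(d)=\e\,(2R_1/d)^{3/4},\qquad \OO=\{t\ge T_1,\ d>2R_1,\ a>\mu(d)\},
\]
and
\[
b(t)=\sup_x(a1_\OO)(t,x),\qquad f=\NN1_{\{t\ge T_1\}\setminus\OO}.
\]
If $\ZZ$ is empty, then $d=\infty$ and $f=0$. By \eqref{null}, \eqref{ball} and Lemma \ref{geom}(b), for all $\rho\ge0$ and all light cones $\Sigma$,
\begin{equation}\label{fest}
\int_{d\ge\rho}|f(t)|\,dx\lec_\e\ang\rho^{-3/4},\quad
\int_{\Sigma\cap\{d\ge\rho\}}|f|\,dx\lec_\e\ang\rho^{-1/4},\quad
\int_\Sigma|f|\,dx\lec R_1^{1/2}.
\end{equation}

For $0<s<1$ define the averaging operator
\[
\Lambda_sg=\int\eta_s(t,x)\,S(-t)g(\cdot-x)\,dX .
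\]
It is bounded on $L^2$ uniformly in $s$, commutes with $S(t)$ and with translations, and satisfies $\|g-\Lambda_sg\|_{L^2}\lec s\|g\|_{H^1}$. For a source $h$ write $F[h]=\Lambda_s\int S(-t)h(t)\,dt$. Then, with $\check\eta_s(X)=\eta_s(-X)$,
\begin{equation}\label{TT}
\ang{F[h_1],F[h_2]}=\int h_2\cdot(\kappa*h_1)\,dX,\qquad \kappa=\check\eta_s*\eta_s*L(G_+-G_-).
\end{equation}

\begin{lem}\label{disp}
If $\e$ is small, and $R_1$ is large depending on $\e$, then $\int b^{9/4}dt\lec1$. Moreover, for every bounded interval $I$,
\[
\|F[\NN1_\OO1_{t\in I}]\|_{L^2}\lec s^{-1/2}\e^{3/40}.
\]
\end{lem}

\begin{proof}
Apply Duhamel's formula from time $T_1$ to $\phi^\top$ and to $q$. Let $b_0(t)$ be the sum of the sup norms of the two free parts. The Strichartz estimate in $L_t^{9/4}L_x^{18}$ \cite{KT} and Bernstein's inequality give $\|b_0\|_{L^{9/4}}\lec1$.

Let $X\in\OO$ with $t\ge T_1+1$, and put $R=d(X)$. We estimate the retarded integrals on $X-\mathcal C$. By \eqref{fest}, the part of $G_+*|f|$ coming from $d\le R/2$ is $O(R_1^{1/2}/R)$. By \eqref{Kest}, the rest is $O(\mu(R)^{7/5})$. By Lemma \ref{cone},
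\[
\big(G_+*|\NN1_\OO|\big)^2\lec b_1(t)^2:=\int_{T_1}^t\ang{t-t'}^{-11/10}\,b(t')^{14/5}\,dt' .
\]
Now \eqref{interp} and \eqref{tan} yield
\[
a(X)\lec b_0(t)+b_1(t)^{8/9}+\big(\e^{-1}R_1^{-4/9}+\e^{11/45}\big)\mu(R).
\]
Since $\mu(R)<a(X)$, the last term can be absorbed. Thus $b\lec b_0+b_1^{8/9}$, and for each $T<\infty$
\[
\int_{T_1}^Tb^{9/4}\lec1+\int_{T_1}^Tb^{14/5}\le1+\e^{11/20}\int_{T_1}^Tb^{9/4}.
\]
This proves the first claim.

For $\delta=2^{-i}\e$, $i\ge0$, let $h_\delta$ be the restriction of $\NN1_\OO1_{t\in I}$ to the times at which $\delta/2<b\le\delta$. Then $\|h_\delta\|_{L^1}\lec\delta\cdot\delta^{-9/4}$, and $|\kappa*h_\delta|\lec s^{-1}\delta^{7/5}$ by \eqref{Kest}. So \eqref{TT} gives $\|F[h_\delta]\|_{L^2}^2\lec s^{-1}\delta^{3/20}$. Sum over $i$.
\end{proof}

The next lemma says that the field of $f$ at distance $T$ is $o(1/T)$.

\begin{lem}\label{weak}
Fix $s$ and $\e$. Let $r_n\to\infty$ and let $Y_n$ be points with time coordinates $s_n$. Let $\chi_n(t)$ satisfy $|\chi_n|+r_n|\chi_n'|\lec1$, and be supported where $s_n-t\simeq r_n$ and $t\gtrsim r_n$. Then $r_n\,\kappa*(\chi_nf)(Y_n)\to0$.
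\end{lem}

\begin{proof}
It is enough to argue along a subsequence. The integration takes place at bounded distance from the backward cone $\Sigma_n$ of $Y_n$, and $r_n|\kappa|\lec1$ there. Choose a maximal family of mutually diverging sequences $Z_n^i\in\ZZ$ at bounded distance from the region of integration. It is finite by Lemma \ref{geom}(b). For each $\rho$, the part of the region with $d\le\rho$ lies at bounded distance from the $Z_n^i$. By \eqref{fest}, the rest contributes $O(\rho^{-1/4})$.

Translate $Z_n^i$ to the origin, and pass to a non-radiating limit $w$ with source $\NN_w$. The set of times at which $\OO$ meets $\{d\le\rho\}$ has finite measure, by Lemma \ref{disp}. So the translates of $f$ converge to $\NN_w$ in $L^1_{\rm loc}$. For the same reason $w$ satisfies $a\lec\ang d^{-3/4}$, where $d$ now refers to its own set $\ZZ$. The translates of $\chi_n$ converge to a constant, and the cones converge to a null hyperplane. Hence $r_n\kappa(Y_n-Z_n^i-X)$ converges locally uniformly to $(1-A(\om))\psi'(t-\om\cdot x)$, for some $\om$ and some $\psi\in C_c^\infty$. By Lemma \ref{plane}, the contribution of a large ball around $Z_n^i$ is arbitrarily small.
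\end{proof}

\begin{proof}[Proof of Proposition \ref{prof}]
By maximality of $J$, for bounded $t$ the amplitude $a(t_n+t,x)$ is small when $n$ is large and $x$ is far from all the $x_n^j$. Therefore
\begin{equation}\label{Nconv}
\NN(t_n+t)-\sum_j\NN^j(t,\cdot-x_n^j)\to0\quad\text{in }L^2,
\end{equation}
locally uniformly in $t$. By \eqref{tan}, the same holds for $\p\phi-\p\phi^\top$. Also $q_L(t_n,x_n^j+\cdot)\rightharpoonup0$. So it suffices to prove
\begin{equation}\label{pyth}
\|q(t_n)-q_L(t_n)\|_{L^2}^2\to\sum_j\|q^j(0)\|_{L^2}^2 .
\end{equation}
The energy identity then follows by orthogonality.

Fix $s$ and $\e$. For an interval $I$ write $F_I=F[\NN1_{t\in I}]$. By Duhamel's formula these vectors are uniformly bounded. Moreover $F_{[t_n,T_2]}$ converges weakly, as $T_2\to\infty$, to $-\Lambda_s(S(-t_n)q(t_n)-q_+)$. Since $S(-t_n)q(t_n)\rightharpoonup q_+$, we obtain
\begin{equation}\label{dd}
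\|\Lambda_s(q-q_L)(t_n)\|_{L^2}^2=-\lim_{T_2\to\infty}\ang{F_{[T_1,t_n]},F_{[t_n,T_2]}}+o_n(1).
\end{equation}
Let $1\ll\tau_+\le\tau_-$. By \eqref{Nconv}, $\ang{F_{[t_n-\tau_-,t_n]},F_{[t_n,t_n+\tau_+]}}$ converges to the sum of the corresponding pairings for the profiles. The profiles are non-radiating, so this sum tends to $-\sum_j\|\Lambda_sq^j(0)\|_{L^2}^2$ if we let first $\tau_-\to\infty$ and then $\tau_+\to\infty$.

The rest of the pairing in \eqref{dd} is
\[
\ang{F_{[T_1,t_n]},F_{[t_n+\tau_+,T_2]}}+\ang{F_{[T_1,t_n-\tau_-]},F_{[t_n,t_n+\tau_+]}} .
\]
By Lemma \ref{disp} we may replace $\NN$ by $f$ here, with an error $O(s^{-1/2}\e^{3/40})$. By \eqref{TT} we are left with the integral of $f(Y')\cdot\kappa(Y'-Y)f(Y)$ over pairs $Y=(t,x)$, $Y'=(t',x')$ with $t<t_n<t'$ and $t'-t\ge\tau_+$. Split it smoothly into pieces $\mathcal I_T$ on which $t'-t\simeq T$, with $T\gtrsim\tau_+$ dyadic. On such a piece $|\kappa|\lec T^{-1}$ and $|x'-x|=t'-t+O(1)$. We make two claims, both uniform in $n$, $T_2$ and $\tau_\pm$.

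\emph{First, $|\mathcal I_T|\lec T^{-3/4}$ for all but boundedly many $T$.} Apply Lemma \ref{geom}(a) with $t_0=t_n$, obtaining points $x_j$. Let $c$ be small. If $d(Y),d(Y')\le cT$, then for some $i,j$
\[
|x-x_i|+|x'-x_j|\le\theta(t'-t)+O(cT+1),
\]
which forces $|x_i-x_j|\simeq T$. For every other $T$, one of the two points has $d\ge cT$. Integrating first in the other point, \eqref{fest} gives $|\mathcal I_T|\lec T^{-1}\cdot T\cdot T^{-3/4}$.

\emph{Second, $\mathcal I_T\to0$ as $T\to\infty$.} For fixed $Y'$, the variable $t$ ranges over $(T_1,t_n)$ or $(T_1,t_n-\tau_-)$. Replace the indicator of this interval by a function which is smooth at scale $\delta T$ and vanishes for $t<T_1+\delta T$. By \eqref{fest}, this changes $\mathcal I_T$ by $O(\delta)$. By Lemma \ref{weak}, the integral in $Y$ is now $o(1/T)$, uniformly in $Y'$. Finally the integral of $|f(Y')|$ over the relevant times is $O(T)$.

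So $\sum_T\mathcal I_T$ is small when $\tau_+$ is large. We conclude that
\[
\limsup_n\Big|\|\Lambda_s(q-q_L)(t_n)\|_{L^2}^2-\sum_j\|\Lambda_sq^j(0)\|_{L^2}^2\Big|\lec s^{-1/2}\e^{3/40}.
\]
Letting $\e\to0$ and then $s\to0$ gives \eqref{pyth}.
\end{proof}

\subsection{Construction of localized profiles}
A nontrivial non-radiating solution is \emph{localized} if its set $\ZZ$ lies at bounded distance from one doubly infinite chain.

\begin{prop}\label{local}
Let $I_n$ be as in Theorem \ref{main}. Consider all sequences $t_n\in I_n$, defined along a subsequence, with $\operatorname{dist}(t_n,\p I_n)\to\infty$. If the number $J$ of profiles of $t_n$ is the largest among these, then all its profiles are localized.
\end{prop}

\begin{proof}
Fix a doubly infinite chain for each profile. If $w^1$ is not localized, it has points $(s_i,z_i)\in\ZZ$ whose distance from its chain tends to infinity. Each of the $J$ chains has a point within time $T_*$ of $s_i$. Let $n(i)\to\infty$ fast enough. Then $u$ has $J+1$ mutually diverging points with $a\ge\e_0/2$, at times within $T_*$ of $t_{n(i)}+s_i$. By conservation of energy, the limits around them are nontrivial at every time. So the admissible sequence $t_{n(i)}+s_i$ has at least $J+1$ profiles, a contradiction.
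\end{proof}

\section{Rigidity argument}\label{rig}

\begin{prop}\label{rigid}
Every localized non-radiating solution is a soliton.
\end{prop}

Fix such a solution. By Lemma \ref{geom}(a), linear interpolation between widely spaced points of a chain gives a curve $\gamma(t)=(t,y(t))$, with $|y'|\le\theta<1$, at bounded distance from $\ZZ$. We may assume $\gamma(0)=0$. From now on
\[
d(X)=|x-y(t)| .
\]
As before, $a\to0$ as $d\to\infty$. Constants may now depend on the solution. Call $\gamma$ \emph{straight} if it lies at bounded distance from a line. In that case we replace it by the line $\gamma(t)=tV$, where $V=(1,\ell)$ and $|\ell|<1$.

\subsection{Step 1: decay}
The freedom in $\beta$ lets us use a fundamental solution which is smooth near $\gamma$.

\begin{lem}\label{kernel}
There is $c>0$ with the following property. For each $X_0$ with $d(X_0)=R>0$ there is $\beta$, in a fixed bounded subset of $C^\infty(\Sp^2)$, such that for $|X-X_0|\le cR$ the function $Y\mapsto K_\beta(X-Y)$ is smooth on $\{d\le2cR\}$. There it solves the free wave equation, vanishes unless $|Y-X_0|\lec R$, and has derivatives $\p^\alpha K_\beta=O(R^{-2-|\alpha|})$.
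\end{lem}

\begin{proof}
The curve meets the light cone of $X_0$ at two points $\gamma(s_\pm)$, and
\[
X_0-\gamma(s_\pm)=r_\pm(\mp1,\nu_\pm),\qquad r_\pm\simeq R,\quad \nu_\pm\in\Sp^2 .
\]
Since $|r_-\nu_--r_+\nu_+|\le\theta(r_-+r_+)$, we have $|\nu_-+\nu_+|\ge1-\theta$. Take $\beta=1$ within distance $(1-\theta)/4$ of $\nu_-$, and $\beta=0$ beyond distance $(1-\theta)/2$. By \eqref{K}, $K_\beta$ vanishes in conic neighborhoods of fixed aperture of the two vectors $X_0-\gamma(s_\pm)$. For any $s$, the vector $X_0-\gamma(s)$ has length $\gtrsim R$, and its distance from the light cone is $\gtrsim\min_\pm|s-s_\pm|$. Away from the cone, $K_\beta$ is smooth and homogeneous of degree $-2$, and it vanishes at timelike vectors. The lemma follows.
\end{proof}

Let $\chi_R$ be a cutoff equal to $1$ on $\{d\le cR\}$ and supported in $\{d\le2cR\}$, with $\p^\alpha\chi_R=O(R^{-|\alpha|})$. We will also use that
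\begin{equation}\label{supp}
|Y-X|\lec d(X)+d(Y)\quad\text{on the support of }K_\beta(X-\cdot).
\end{equation}

\begin{lem}\label{decay}
We have $|\phi|\lec\ang d^{-1}$, $|v|\lec\ang d^{-2}$ and $|\p v|\lec\ang d^{-7/4}$.
\end{lem}

\begin{proof}
Let $d(X_0)=R$ be large. In Lemma \ref{rep} split $\NN=\chi_R\NN+(1-\chi_R)\NN$. Since $\|\NN(t)\|_{L^1}\lec1$, Lemma \ref{kernel} gives $\p^\alpha K_\beta*(\chi_R\NN)=O(R^{-1-|\alpha|})$ near $X_0$. Let $\delta$ be the supremum of $|K_\beta|*(|\NN|1_{d\ge cR})$ on $X_0-\mathcal C$. By \eqref{interp} and \eqref{tan},
\begin{equation}\label{iter}
|\phi(X_0)|\lec R^{-1}+\delta,\qquad |v(X_0)|\lec R^{-2}+\delta^{8/9}.
\end{equation}
Put $\bar a(R)=\sup_{d\ge R}a$. By \eqref{Kest}, $\bar a(R)\lec R^{-1}+\bar a(cR)^{56/45}$. As $\bar a(R)\to0$, for large $R$ we get $R\bar a(R)\le C+\frac12cR\,\bar a(cR)$. Hence $a\lec\ang d^{-1}$, and then \eqref{iter} gives $|v|\lec\ang d^{-56/45}$.

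Suppose $|v|\lec\ang d^{-j}$ with $j>1$. Then $|\NN|\lec\ang d^{-1-2j}$. The measure $|K_\beta|$ has mass $O(T^2)$ on the ball $|X|\le T$, so \eqref{supp} gives $\delta\lec R^{1-2j}$. By \eqref{iter} we can replace $j$ by $\min(2,\frac89(2j-1))$. The map $j\mapsto\frac89(2j-1)$ has the repelling fixed point $\frac87<\frac{56}{45}$, so we reach $j=2$ in finitely many steps. The bound on $\p v$ follows by interpolation with the $C^8$ bound.
\end{proof}

In particular $|\NN|\lec\ang d^{-5}$, and Lemma \ref{plane} applies.

\subsection{Step 2: vanishing of the multipoles}
Let $\M_m$ be the space of measures $\mu=\mu_t\,dt$ on $\R^{1+3}$ with $\operatorname{ess\,sup}_t\int\ang d^m\,d|\mu_t|<\infty$. Let $\Xi$ be the set of vectors $\xi=(1,-\om)$, $\om\in\Sp^2$, so that $\xi\cdot X=t-\om\cdot x$. We consider bounded functions $h$ satisfying:
\begin{itemize}
\item[(H1)] $Lh$ annihilates $\psi(\xi\cdot X)$ for all $\xi\in\Xi$ and $\psi\in C_c^\infty(\R)$.
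\item[(H2)] Either $\gamma$ is not straight, or $\gamma(t)=tV$ and $h=h_0(\cdot+\tau V)-h_0$ for some $\tau\in\R$ and some bounded $h_0$.
\end{itemize}

\begin{lem}\label{div}
Let $m>1$, let $h\in\M_m$ satisfy \textup{(H1)} and \textup{(H2)}, and let $g$ be a component of $Lh$. For each integer $k$ with $1\le k<m+1$ we can write
\begin{equation}\label{order}
g=\sum_{|\alpha|=k}\p^\alpha H_\alpha+\Box\sum_{|\alpha|\le k-2}\p^\alpha H'_\alpha,\qquad H_\alpha\in\M_{m+1-k},\quad H'_\alpha\in\M_{m-1-|\alpha|}.
\end{equation}
\end{lem}

\begin{proof}
The case $k=1$ is clear. Assume \eqref{order} with $k<m$. Then all the measures in it belong to some $\M_{m'}$ with $m'>1$.

Let $\PP_k$ be the space of homogeneous polynomials of degree $k$ in $\xi\in\R^4$. Put $\Theta(\xi)=\xi_0^2-\xi_1^2-\xi_2^2-\xi_3^2$ and $\lambda_Z(\xi)=\xi\cdot Z$. The elements of $\PP_k$ which vanish on $\Xi$ are the multiples of $\Theta$. Regard $H=\sum H_\alpha\xi^\alpha$ as a $\PP_k$-valued measure, and let
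\[
\Gamma(t)=\int_0^tH_{t'}(\R^3)\,dt'\in\PP_k .
\]

\emph{The accumulated charge.} Let $\xi\in\Xi$. On the slab $|\xi\cdot(X-\gamma(t_0))|\le1$ we have $d\ge(1-\theta)|t-t_0|-1$. The same holds on the two wedges between the hyperplanes $t=t_0$ and $\xi\cdot X=\xi\cdot\gamma(t_0)$. Since $m'>1$, our measures have uniformly bounded mass on these sets. So we may test \eqref{order} against $\psi(\xi\cdot X)$, which is annihilated by $\Box$. By (H1), the image of the measure $H(\xi)$ under $X\mapsto\xi\cdot X$ has vanishing $k$-th derivative. It has bounded mass on unit intervals, so it equals $c(\xi)\,d\sigma$ for a bounded function $c$ on $\Xi$. The bound on the wedges now gives
\begin{equation}\label{Gamma}
\Gamma(t)=c\,\lambda_{\gamma(t)}+O(1)\quad\text{on }\Xi,\text{ uniformly in }t .
\end{equation}

\emph{The function $c$ is a polynomial.} We claim that $c$ is the restriction of an element of $\PP_{k-1}$. Let $\mathcal L$ be the space of all $Z\in\R^4$ for which $c\lambda_Z$ is the restriction of an element of $\PP_k$. The distance from $c\lambda_Z$ to $\PP_k|_\Xi$ is a seminorm in $Z$ with kernel $\mathcal L$. So by \eqref{Gamma}, $\gamma$ lies at bounded distance from $\mathcal L$. Thus $\mathcal L$ contains a timelike vector $V$, which we take to be the direction of $\gamma$ if $\gamma$ is straight. Write $c\lambda_V=P$ with $P\in\PP_k$. On the hyperplane $\lambda_V=0$ the form $\Theta$ is definite in three variables, hence irreducible over $\mathbb C$. So it is enough to show that $P$ vanishes on
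\[
\mathcal Y=\{\zeta\in\mathbb C^4:\Theta(\zeta)=\lambda_V(\zeta)=0\}.
\]
Indeed $P$ then lies in the ideal generated by $\Theta$ and $\lambda_V$, and $\lambda_V\ne0$ on $\Xi$.

If $\gamma$ is not straight, $\mathcal L$ contains a vector $V'$ independent of $V$. Write $c\lambda_{V'}=P'$. Then $P\lambda_{V'}-P'\lambda_V$ is a multiple of $\Theta$, so $P\lambda_{V'}=0$ on $\mathcal Y$. As $\lambda_{V'}$ vanishes on at most two lines of $\mathcal Y$, we get $P=0$ on $\mathcal Y$.

Suppose that $\gamma(t)=tV$, and let $\zeta\in\mathcal Y$. By \eqref{Gamma}, $\Gamma(t)(\zeta)=tP(\zeta)+O(1)$. Choose $\chi\in C_c^\infty(\R^4)$ with $\int\chi(tV)dt=1$, and test \eqref{order} against
\[
\psi_T(X)=\chi(X/T)\,(\zeta\cdot X)^k .
\]
We have $|\zeta\cdot X|\lec d$ and $\Box(\zeta\cdot X)^k=0$. Hence
\begin{align*}
\p^\alpha\psi_T&=k!\,\zeta^\alpha\chi(tV/T)+O(d/T)&&(|\alpha|=k),\\
\p^\alpha\Box\psi_T&=O(d^{k-1-|\alpha|}/T)&&(|\alpha|\le k-2),
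\end{align*}
and all these terms are supported in $|t|\lec T$. So the right side of \eqref{order} gives $(-1)^kk!\,TP(\zeta)+O(1)$. The left side gives the pairing of $h$ with $\p\psi_T=O(\ang d^{k-1})$. The region $d\ge R$ contributes $O(TR^{k-1-m})$. In the region $d<R$ we use (H2) and move the difference onto the test function, which gives $O_R(1)$. So the left side is $o(T)$, and $P(\zeta)=0$. This proves the claim.

\emph{Raising the order.} The current $\dot\gamma\,\delta_{y(t)}dt$ is divergence free. So we may subtract $c\,\lambda_{\dot\gamma}\,\delta_{y(t)}dt$ from $H$ without changing \eqref{order}. By \eqref{Gamma}, the new $\Gamma$ is bounded on $\Xi$. Fix a complement of $\Theta\PP_{k-2}$ in $\PP_k$, and move the component of $H$ in $\Theta\PP_{k-2}$ into the second sum in \eqref{order}. Now $\Gamma$ is bounded in $\PP_k$.

It remains to observe that a measure $\mu\in\M_{m'}$ for which $\Gamma(t)=\int_0^t\mu_{t'}(\R^3)dt'$ is bounded is the space-time divergence of a measure in $\M_{m'-1}$. In fact
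\[
\mu=\p_\nu\big(\Gamma\dot\gamma^\nu\delta_{y(t)}dt\big)+\dv_x\mu',
\]
where, writing $y=y(t)$,
\[
\int\psi\,d\mu_t'=-\int\!\!\int_0^1\psi(y+s(x-y))\,(x-y)\,ds\,d\mu_t(x).
\]
Applying this to each $H_\alpha$ gives \eqref{order} with $k+1$ in place of $k$.
\end{proof}

\begin{lem}\label{gain}
Let $j\ge2$ be an integer. Suppose that $h$ satisfies \textup{(H1)} and \textup{(H2)}, and that $\|h(t)\|_{L^2(d\ge R)}\lec R^{-3/2-j}$ for all $t$ and all $R\ge1$. If $\tilde q=L(K_\beta*h)$ for every $\beta$, then for all $t$ and all $R\ge1$
\[
\|\tilde q(t)\|_{L^2(d\ge R)}\lec R^{1/2-j}.
\]
\end{lem}

\begin{proof}
We have $\int_{d\ge R}|h(t)|dx\lec R^{-j}$, so $h\in\M_m$ with $m=j-\frac12$. Thus Lemma \ref{div} applies with $k=j$. On a ball $|X-X_0|\le cR$ as in Lemma \ref{kernel}, write
\[
\tilde q=K_\beta*(\chi_RLh)+K_\beta*((L\chi_R)h)+LK_\beta*((1-\chi_R)h).
\]
In the first term insert \eqref{order}, and move the derivatives onto $\chi_RK_\beta(X-\cdot)$. The $H_\alpha$ contribute $O(R\cdot R^{-2-j})$. Since $\Box(\chi_RK_\beta(X-\cdot))$ is supported where $d\simeq R$, each $H_\alpha'$ contributes
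\[
O\big(R\cdot R^{-(m-1-|\alpha|)}R^{-4-|\alpha|}\big)=O(R^{-2-m}).
\]
The second term is $O(R^{-2-j})$. So at each time these two terms have norm $O(R^{1/2-j})$ in $L^2$ of the ball.

For the third term, decompose $h$ into pieces with $d\simeq\rho\gtrsim R$. By \eqref{supp}, each piece matters only on a time interval of length $O(\rho)$. By \eqref{KL2} its contribution in $L^2$ is $O(\rho^{-1/2-j})$. Finally cover $\{d\simeq R\}$ at time $t$ by $O(1)$ such balls, and sum over dyadic $R$.
\end{proof}

\emph{The curve is straight.} If it were not, Lemma \ref{gain} would apply with $h=\NN$, $\tilde q=q$ and $j=2$. It would give $\int d\cdot e\,dx\lec1$ uniformly in $t$. But $\frac d{dt}\int x\,e\,dx=\mathcal P$, so $\E y(t)-\mathcal Pt$ would be bounded, a contradiction. Thus $\gamma(t)=tV$.

Fix $\tau\in\R$. For any quantity $g$, write $\tilde g=g(\cdot+\tau V)-g$. Then $h=\tilde\NN$ satisfies (H1) and (H2), and $\tilde q=L(K_\beta*h)$. By Lemma \ref{decay} and the form of $\NN$, for large $d$
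\begin{equation}\label{lin}
|\tilde\NN|\lec d^{-3}|\tilde q|+d^{-4}|\tilde\phi^\top| .
\end{equation}
We claim that for every $j\ge2$
\begin{equation}\label{rapid}
\sup_t\|\tilde q(t)\|_{L^2(d\ge R)}\lec_jR^{3/2-j}\qquad(R\ge1).
\end{equation}
For $j=2$ this follows from Lemma \ref{decay}. Assume it for $j$. Hardy's inequality on the exterior of a ball gives the same bound for $\tilde\phi^\top/d$. Then \eqref{lin} gives $\|h(t)\|_{L^2(d\ge R)}\lec R^{-3/2-j}$, and Lemma \ref{gain} gives \eqref{rapid} for $j+1$.

By interpolation with the bounds on higher derivatives, $\tilde\phi^\top$, $\tilde q$ and their first derivatives are $O(\ang d^{-j})$ for every $j$.

\subsection{Step 3: unique continuation}

\begin{lem}\label{carl}
Let $W\in C^2(\R^{1+3})$ be vector valued. Suppose that $|W|+|\p W|\lec_j\ang x^{-j}$ for every $j$, and that $|\Box W|\lec\ang x^{-5/2}(|W|+|\p W|)$. Then $W=0$.
\end{lem}

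\begin{proof}
Write $r=|x|=e^s$, and let $\varphi(s)=\lambda\log(r(1+r))$ with $\lambda$ large. Then $\lambda\le\varphi'\le2\lambda$, $\varphi''=\lambda r/(1+r)^2$ and $|\varphi''''|\lec\varphi''$. Suppose first that $W$ is a test function supported in $r>0$, and put $w=e^\varphi r^{1/2}W$. Then
\[
-e^\varphi r^{5/2}\Box W=P_1w+P_2w,
\]
where
\[
P_1=\p_s^2+\varphi'^2-\tfrac14+\Delta_{\Sp^2}-r^2\p_t^2,\qquad P_2=-2\varphi'\p_s-\varphi'' .
\]
In $L^2(dt\,ds\,d\om)$, integration by parts gives
\begin{align*}
2\ang{P_1w,P_2w}&=\int4\varphi''w_s^2+(4\varphi'^2\varphi''-\varphi'''')w^2+4\varphi'r^2w_t^2,\\
\ang{P_1w,\varphi''w}&=\int\varphi''\big(r^2w_t^2-w_s^2-|\nabla_{\Sp^2}w|^2+(\varphi'^2-\tfrac14)w^2\big)+\tfrac12\varphi''''w^2 .
\end{align*}
By the first identity, $\|(P_1+P_2)w\|^2$ controls $\|P_1w\|^2$ and $\int\varphi''(\lambda^2w^2+w_s^2+r^2w_t^2)$. By the second, it also controls $\int\varphi''|\nabla_{\Sp^2}w|^2$. In terms of $W$,
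\begin{equation}\label{carleman}
\lambda\int e^{2\varphi}\,\frac{|W|^2+r^2|\p W|^2}{r(1+r)^2}\,dX\le C\int e^{2\varphi}r^2|\Box W|^2\,dX,
\end{equation}
with $C$ independent of $\lambda$.

The weight vanishes to high order at $r=0$ and grows polynomially. So by approximation, \eqref{carleman} applies to $\chi(t/T)W$, where $W$ is as in the lemma and $\chi\in C_c^\infty(\R)$ has $\chi(0)=1$. For a fixed large $\lambda$, the terms coming from $\chi\Box W$ are absorbed on the left. The terms containing derivatives of $\chi$ are $O_\lambda(T^{-1})$. Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Put $W_0=(\tilde\phi^\top,\tilde q)$ and $W_1=(\tilde\phi,\tilde v)$. We have $\Box\tilde\phi^\top=\tilde\NN_0$ and $\Box\tilde q=L\tilde\NN$. Choose $R_0$ large. By Lemma \ref{decay} and the form of $\NN$, on $\{d\ge R_0\}$
\[
|\Box W_0|\lec d^{-11/4}(|W_0|+|\p W_0|),\qquad |W_1|+|\p W_1|\lec|W_0|+|\p W_0| .
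\]
The slowest coefficient here is $|\phi||\p q|$. Since $\Box(\phi,v)$ is a smooth function of $(U,v,\p v)$, we also have $|\Box W_1|\lec|W_1|+|\p W_1|$ everywhere.

Let $W=(W_0,\chi W_1)$, where $\chi$ is a smooth function of $d$ which equals $1$ for $d\le R_0$ and $0$ for $d\ge2R_0$. After a Lorentz change of coordinates taking $\gamma$ to the time axis, we have $d\simeq|x|$, and $W$ satisfies the hypotheses of Lemma \ref{carl}. So $W=0$, and hence $W_1=0$. Since $\tau$ was arbitrary, $u$ is invariant under all translations along $V=(1,\ell)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $t_n$ as in Proposition \ref{local}. Its profiles are localized, so by Proposition \ref{rigid} they are solitons. Proposition \ref{prof} gives the energy identity and \eqref{res} for $s=0$. All the terms in \eqref{res} are bounded in $H^{10}$, so the other values of $s$ follow by interpolation.
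\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $\E_*=\E(u)-\E(v_L)$. If $\E_*<2\mathfrak m$, the energy identity excludes $J\ge2$ in Theorem \ref{main}.

Assume that $J\ge2$ never occurs. Every sequence of times tending to infinity has a subsequence which, after relabeling, is admissible in Proposition \ref{local} for $I_n=[n,\infty)$. By Propositions \ref{local} and \ref{rigid}, the largest number of profiles is attained by solitons. It is therefore at most one.

If $\E_*=0$, then by Proposition \ref{prof} no sequence has a profile, and $v(t)-v_L(t)\to0$. If $\E_*>0$, every sequence has exactly one profile, of energy $\E_*$. This number is maximal, so the profile is a soliton. For large $t$, let $x(t)$ be the spatial position of a point of $\ZZ$ within time $T_*$ of $t$. Let $\mathcal K$ be the set of limits of $u(t_n+\cdot,x(t_n)+\cdot)$ with $t_n\to\infty$. It consists of solitons and is compact for local convergence. Its elements all have energy $\E_*$, so it is compact in the energy norm. Proposition \ref{prof}, applied to an arbitrary sequence, gives the conclusion.
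\end{proof}

\begin{proof}[Proof of Corollary \ref{wm}]
Take $\Omega=0$ and $E=B=0$. After a linear change of variables, a soliton is a smooth harmonic map $\R^3\to N$ of finite energy. By the Pohozaev identity such a map is constant. So the solution has no nontrivial profile. By Theorem \ref{one} it scatters, and $a(t,\cdot)\to0$ uniformly. Thus $U(t)$ is homotopic to a constant for large $t$, and so is $U(0)$.
\end{proof}

\end{document}
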